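\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\kk{\Bbbk}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\rk{\operatorname{rk}}

\title[Highly connected free complexes]{On the Halperin--Carlsson conjecture for highly connected complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a finite complex with a free action of $(\ZZ/p)^r$, or an almost free action of an $r$-torus, whose reduced cohomology lies in degrees $n,\dots,d$.
We show that if $d+r+1\leq\rho(n+1)$ then the total Betti number of $X$ exceeds $\frac{1}{2r}\big(\frac{\sqrt\rho+1}{\sqrt\rho-1}\big)^{r-1}$.
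For $\rho<9$ and $r\gg0$ this proves the Halperin--Carlsson conjecture, rationally and at every prime.
We also show that a finite group which acts freely on a product of $k$ spheres with dimensions in bounded ratio has rank $O(k)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group $(\ZZ/p)^r$ or the torus $T^r$, and let $\FF$ denote $\FF_p$ in the first case and $\QQ$ in the second.
For a non-empty finite $G$-CW complex $X$ we write
\[
b(X)=\sum_j\dim H^j(X;\FF).
\]
A classical theorem of Smith says that $(\ZZ/p)^2$ cannot act freely on a sphere.
The \emph{rank conjecture} predicts that if $(\ZZ/p)^r$ acts freely on a product of $k$ spheres then $r\leq k$ and, conversely, that a finite group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres.
The converse is usually approached through high join powers of spherical fibrations, and it is the motivation for Libman's study \cite{Libman} of the self equivalences of $S(V)^{*n}$.
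This paper concerns the first half of the problem.
Its general form is the conjecture of Halperin \cite{Halperin} and Carlsson \cite{Carlsson86} that
\[
b(X)\geq 2^r
\]
whenever the action of $G$ is free or, in the case of a torus, almost free.

For $p=2$ this was recently proved by VandeBogert \cite{VandeBogert}.
At odd primes and in characteristic zero much less is known, and the analogous statement for chain complexes is false by Iyengar and Walker \cite{IW}.
The inequality $b(X)^{p-1}\geq p^r$ is announced in \cite{VandeBogert} as joint work with Walker.
It is exponential in $r$, but its base tends to $1$ as $p$ grows.
For lower bounds in the case of a torus see Zoller \cite{Zoller} and the references there.

At odd primes, the inequality $r\leq k$ for products of spheres was established by Carlsson \cite{Carlsson82} and Adem--Browder \cite{AB} when the spheres have the same dimension, and by Hanke \cite{Hanke} when $p>3\dim X$.
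Okutan and Yal\c{c}{\i}n \cite{OY} proved it for homologically trivial actions when the dimensions of the spheres are large compared with their differences.

\begin{defn}\label{def spread}
The \emph{corank} of $X$ is $c=r-\max_{x\in X}\rk G_x$, where the rank of a closed subgroup of a torus is its dimension.
Let $\rho>1$.
We say that $X$ has \emph{spread at most $\rho$} if there are integers $0\leq n\leq d$ such that $\tilde H^j(X;\FF)=0$ unless $n\leq j\leq d$, and
\[
d+c+1\leq\rho\,(n+1).
\]
\end{defn}

Free and almost free actions have corank $r$.
Our main result is an exponential bound whose base does not depend on the prime.
All the results stated below are proved in Section \ref{sec main}.

\begin{thm}\label{thm main}
Let $X$ be a finite $G$-CW complex of corank $c\geq1$ and spread at most $\rho$.
Then
\[
b(X)>\frac1{2c}\left(\frac{\sqrt\rho+1}{\sqrt\rho-1}\right)^{c-1}.
\]
\end{thm}

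\begin{cor}\label{cor HC}
For any $1<\rho<9$ there is a number $c_0$, which depends only on $\rho$, such that $b(X)\geq2^c$ for every finite $G$-CW complex of corank $c\geq c_0$ and spread at most $\rho$.
For $\rho=2$, $4$ and $8$ one may take $c_0=1$, $11$ and $140$ respectively.
\end{cor}

A product of many spheres has large spread, but it has little cohomology in low degrees.
The same method then gives the inequality $r\leq k$ up to a factor which is independent of $k$ and of $p$.
Nothing is assumed about the action on cohomology or about the parity or the size of the dimensions.

\begin{thm}\label{thm spheres}
There is an absolute constant $C$ with the following property.
Let $X$ be a finite $G$-CW complex of corank $c$ which has the same Betti numbers over $\FF$ as $S^{n_1}\times\dots\times S^{n_k}$, where all $n_i\geq1$.
Let $\lambda$ be the ratio of the mean of the $n_i$ to their minimum.
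Then
\[
c\leq C\sqrt\lambda\,\log(e\lambda)\cdot k.
\]
In particular, this bounds the rank of any finite group which acts freely and cellularly on a finite complex homotopy equivalent to this product.
\end{thm}

We do not prove either conjecture in general.
What is missing from Corollary \ref{cor HC} can be described exactly.
By a construction with join powers, Carlsson's conjecture at a prime $p$ is equivalent to the first assertion of the corollary for free actions of elementary abelian $p$-groups and \emph{all} $\rho$; see Proposition \ref{prop joins}.

Both theorems follow from one family of linear inequalities between the Betti numbers of $X$, indexed by the polynomials of degree less than $c$ (Lemma \ref{lem key}).
Its proof combines two known ideas.
The first is the pairing of free complexes with supernatural bundles, due to Eisenbud--Schreyer \cite{ES} and made functorial by Eisenbud--Erman \cite{EE}.
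Boij--S\"oderberg theory, to which these papers belong, was applied to torus actions in \cite{Zoller}.
The second is Carlson's theory of rank varieties \cite{Carlson}, in the global form used by Benson and Pevtsova \cite{BP}.
Our use of Chebyshev polynomials is modelled on approximate inclusion--exclusion \cite{LN}, and the device of multiplying such polynomials over dyadic scales appears in \cite{Sherstov}.

\section{Isotropy groups and shifted subgroups}\label{sec isotropy}

We first remove the torus from the discussion.

\begin{lem}\label{lem torus}
Let $X$ be a finite $T^r$-CW complex of corank $c$.
For every sufficiently large prime $p$ there is a finite $(\ZZ/p)^r$-CW complex of corank $c$ whose Betti numbers over $\FF_p$ are the rational Betti numbers of $X$.
\end{lem}

\begin{proof}
The homology of $X$ is finitely generated and $X$ has finitely many isotropy groups.
Suppose that $H_*(X;\ZZ)$ has no $p$-torsion and that $p$ does not divide the number of components of any isotropy group.
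Let $E\cong(\ZZ/p)^r$ be the $p$-torsion subgroup of $T^r$.
Then $E_x$ has rank $\dim (T^r)_x$ for every $x\in X$.
By \cite{Illman}, a finite CW complex for a compact Lie group, when restricted to a closed subgroup, has the equivariant homotopy type of a finite CW complex.
An $E$-homotopy equivalence preserves the Betti numbers and the set of subgroups which have a fixed point, hence also the corank.
\end{proof}

From now on $G=(\ZZ/p)^r$, with a basis $g_1,\dots,g_r$.
Let $\kk$ be an algebraic closure of $\FF_p$ and use the basis to identify $G\otimes\kk$ with $\kk^r$.
For $\xi\in\kk^r$ set
\[
\theta_\xi=\sum_{i=1}^r\xi_i(g_i-1)\in\kk G.
\]
Clearly $\theta_\xi^p=0$.
The group generated by $1+\theta_\xi$ is a shifted subgroup in the sense of \cite{Carlson}.

\begin{lem}\label{lem subspace}
Let $X$ be a finite $G$-CW complex of corank $c\geq1$.
There is a subspace $W\subseteq\kk^r$ of dimension $c$ such that, for every $0\neq\xi\in W$ and every isotropy group $H$ of $X$, the module $\kk[G/H]$ is free over $\kk[\theta_\xi]\cong\kk[z]/(z^p)$.
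\end{lem}

\begin{proof}
There are finitely many subspaces $H\otimes\kk$, each of dimension at most $r-c$.
Since $\kk$ is infinite, some subspace $W$ of dimension $c$ meets all of them trivially.

Fix $0\neq\xi\in W$ and $H$.
Set $Q=G/H$, let $m$ be its rank and let $J$ be the augmentation ideal of $\kk Q$.
The assignment $g-1\mapsto g$ identifies $J/J^2$ with $Q\otimes\kk$.
Hence the image $y_1$ of $\theta_\xi$ in $\kk Q$ lies in $J$ but not in $J^2$.
Choose $y_2,\dots,y_m\in J$ which complete it to a basis of $J/J^2$.
These $m$ elements generate the algebra $\kk Q$ and their $p$th powers vanish.
By counting dimensions, $\kk Q\cong\kk[y_1,\dots,y_m]/(y_1^p,\dots,y_m^p)$, which is free over $\kk[y_1]/(y_1^p)$.
\end{proof}

\section{Line bundles and their cohomology}\label{sec bundles}

In this section we recall the calculation which underlies the characteristic free construction of supernatural bundles in \cite{ES}.

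Fix $s\geq0$ and let $Y=(\PP^1)^s$ over $\kk$; it is a point if $s=0$.
Let $\cL$ denote the line bundle $\cO(1,\dots,1)$.
If $[\alpha_l:\beta_l]$ are coordinates on the $l$th factor, the identity
\[
\prod_{l=1}^s(\alpha_l+\beta_lz)=t_0+t_1z+\dots+t_sz^s
\]
defines sections $t_0,\dots,t_s$ of $\cL$.
They have no common zero because a product of non-zero polynomials is non-zero.

\begin{lem}\label{lem bundles}
Let $a_1,\dots,a_s$ be positive integers and set $\cE=\cO(a_1-1,\dots,a_s-1)$.
Then for any $v\in\ZZ$ the groups $H^i(Y;\cE\otimes\cL^v)$ vanish unless $0\leq i\leq s$, and
\[
\dim H^i(Y;\cE\otimes\cL^v)\leq\prod_{l=1}^s|a_l+v|.
\]
Moreover, $\dim H^0(Y;\cE)=a_1\cdots a_s$.
\end{lem}

\begin{proof}
The cohomology of $\cO(a-1)$ on $\PP^1$ has dimension $|a|$.
It lies in degree $0$ if $a>0$ and in degree $1$ if $a<0$.
Now apply the K\"unneth formula.
\end{proof}

\section{An equivariant cohomology theory}\label{sec functor}

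The aim of this section is to construct a cohomology theory for complexes of $\kk G$-modules which vanishes on the cochains of $X$ and whose coefficients are given by Lemma \ref{lem bundles}.

Fix a finite $G$-CW complex $X$ of corank $c\geq1$ and a subspace $W$ as in Lemma \ref{lem subspace}.
Set $s=c-1$.
Fix positive integers $N,a_1,\dots,a_s$ and let $Y$, $\cL$ and $\cE$ be as in Section \ref{sec bundles}.
Choose linear forms $\ell_1,\dots,\ell_r$ in $c$ variables such that $(\ell_1,\dots,\ell_r)\colon\kk^c\to\kk^r$ is an isomorphism onto $W$, and set
\[
f_i=\ell_i(t_0^N,\dots,t_s^N)\in H^0(Y;\cL^N).
\]
At any closed point of $Y$, after trivializing $\cL$, the value of $(f_1,\dots,f_r)$ is a non-zero vector of $W$.

Define $\psi\colon\ZZ\to\ZZ$ by
\[
\psi(2q)=pq,\qquad\psi(2q+1)=pq+1.
\]
For a finite dimensional $\kk G$-module $M$ consider the vector bundles
\[
\cT^m(M)=M\otimes_\kk\cE\otimes\cL^{N\psi(m)},\qquad(m\in\ZZ).
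\]
The operator $\theta=\sum_i(g_i-1)\otimes f_i$ raises the exponent of $\cL$ by $N$.
Its summands commute, so $\theta^p=0$.
We obtain a cochain complex $\cT^*(M)$ of the form
\[
\dots\to\cT^{2q}(M)\xrightarrow{\ \theta\ }\cT^{2q+1}(M)\xrightarrow{\ \theta^{p-1}\ }\cT^{2q+2}(M)\to\cdots
\]

\begin{defn}
Fix a finite affine open cover of $Y$.
Let $F(M)$ be the total complex of the alternating \v{C}ech complex of $\cT^*(M)$.
If $C^*$ is a bounded complex of finite dimensional $\kk G$-modules, let $F(C^*)$ be the total complex obtained by applying $F$ to each of its terms.
Set
\[
\gamma(e)=\dim H^eF(\kk),
\]
where $\kk$ is the trivial module.
\end{defn}

The \v{C}ech degree and the degree in $C^*$ are bounded, so only finitely many terms contribute to each total degree.
Hence the spectral sequences of these multiple complexes converge.
The functor $F$ is exact, because each term of $F(M)$ is the tensor product of $M$ with a fixed vector space.
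It follows that $F$ preserves quasi-isomorphisms of bounded complexes, and that short exact sequences of such complexes give rise to long exact sequences in $H^*F(-)$.

\begin{prop}\label{prop functor}
The functor $F$ has the following properties.
\begin{itemize}
\item[(a)]
For any $e\in\ZZ$,
\[
\gamma(e)=\sum_{i=0}^s\dim H^i(Y;\cE\otimes\cL^{N\psi(e-i)}).
\]
\item[(b)]
For any bounded complex $C^*$ of finite dimensional $\kk G$-modules,
\[
\dim H^eF(C^*)\leq\sum_j\dim H^j(C^*)\cdot\gamma(e-j).
\]
\item[(c)]
If $C^*(X)$ is the cellular cochain complex of $X$ with coefficients in $\kk$, then $F(C^*(X))$ is acyclic.
\end{itemize}
\end{prop}

\begin{proof}
On the trivial module $\theta=0$.
Thus $F(\kk)$ is the direct sum of the \v{C}ech complexes of the line bundles $\cE\otimes\cL^{N\psi(m)}$, each shifted up by $m$.
This proves (a).

The only simple $\kk G$-module is $\kk$.
Therefore a composition series of a module $M$ shows that $\dim H^eF(M)\leq\dim M\cdot\gamma(e)$.
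The canonical truncations of $C^*$ form a finite filtration whose $j$th quotient is quasi-isomorphic to the module $H^j(C^*)$ placed in degree $j$.
Point (b) follows from the long exact sequences.

The terms of $C^*(X)$ are finite sums of modules $M=\kk[G/H]$ where $H$ is an isotropy group.
So for (c) it suffices to show that $F(M)$ is acyclic for these modules.
The fibre of $\cT^*(M)$ at a closed point of $Y$ is the complex
\[
\dots\to M\xrightarrow{\ \theta_\xi\ }M\xrightarrow{\ \theta_\xi^{p-1}\ }M\to\cdots
\]
for some $0\neq\xi\in W$.
By Lemma \ref{lem subspace} it is exact, and its differentials have ranks $\frac{p-1}p\dim M$ and $\frac1p\dim M$.
Thus the differentials of $\cT^*(M)$ have constant rank on the variety $Y$.
Their kernels and images are therefore subbundles, and $\cT^*(M)$ is an exact complex of coherent sheaves.
Its sections over any affine open subset form an exact complex.
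All the intersections of members of the cover are affine, so the finite filtration of $F(M)$ by \v{C}ech degree has acyclic quotients.
\end{proof}

\section{The key lemma}\label{sec key}

We will write $\tilde b_j$ for $\dim\tilde H^j(X;\FF_p)$.

\begin{lem}\label{lem key}
Let $X$ be a non-empty finite $G$-CW complex of corank $c\geq1$.
Then every polynomial $h\in\CC[u]$ of degree less than $c$ satisfies
\begin{equation}\label{eq key}
|h(0)|\ \leq\ c\sum_{j\geq0}\tilde b_j\max_{j+1\leq u\leq j+c+1}|h(u)|.
\end{equation}
\end{lem}

\begin{proof}
Set $s=c-1$.
We may assume that $h(0)=1$, and then
\[
h(u)=\prod_{l=1}^s(1-v_lu)
\]
for some complex numbers $v_l$, possibly zero.
If $u\geq0$ then $|1-v_lu|\geq\big|1-|v_l|u\big|$.
Hence replacing $v_l$ with $|v_l|$ does not increase the right hand side of \eqref{eq key}, and we may assume that $v_l\geq0$.
The right hand side is continuous in the $v_l$, so we may further assume that they are positive rational numbers.
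Choose $N\geq1$ such that all the numbers
\[
a_l=\frac{pN}{2v_l}
\]
are integers.
Let $F$ and $\gamma$ be defined as in Section \ref{sec functor} with these parameters, and set $A=a_1\cdots a_s$.

Let $\bar C^*$ be the cokernel of the inclusion $\kk\to C^*(X)$ of the constant $0$-cochains.
Then $\dim H^j(\bar C^*)=\tilde b_j$.
By Proposition \ref{prop functor}(c) the connecting homomorphism $H^{-1}F(\bar C^*)\to H^0F(\kk)$ is an isomorphism.
Proposition \ref{prop functor}(b) now gives
\begin{equation}\label{eq gamma}
\gamma(0)\leq\sum_{j\geq0}\tilde b_j\,\gamma(-1-j).
\end{equation}

It remains to estimate the two sides.
The summand $i=0$ in Proposition \ref{prop functor}(a) and Lemma \ref{lem bundles} show that $\gamma(0)\geq A$.
For $m\geq1$ set $u_m=-\frac2p\,\psi(-m)$.
By inspection,
\[
u_m=\begin{cases}m&\text{if $m$ is even,}\\ m+1-\frac2p&\text{if $m$ is odd,}\end{cases}
\]
so $m\leq u_m\leq m+1$.
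By the choice of the $a_l$,
\[
\prod_{l=1}^s\big|a_l+N\psi(-m)\big|=\prod_{l=1}^s\Big|a_l-\frac{pN}2u_m\Big|=A\,|h(u_m)|.
\]
Apply Proposition \ref{prop functor}(a) and Lemma \ref{lem bundles} with $e=-1-j$ and $m=j+1+i$, where $0\leq i\leq c-1$.
We obtain
\[
\gamma(-1-j)\leq A\sum_{m=j+1}^{j+c}|h(u_m)|\leq cA\max_{j+1\leq u\leq j+c+1}|h(u)|.
\]
Substitute these estimates in \eqref{eq gamma} and divide by $A$.
\end{proof}

\begin{remark}
The proof uses only the augmented complex of $\kk G$-modules $\kk\to C^*(X)$, and not the cup product.
In view of the examples in \cite{IW}, one should not expect Lemma \ref{lem key} alone to give the bound $2^c$ without some hypothesis on the degrees.
\end{remark}

\section{Chebyshev polynomials}\label{sec chebyshev}

To use Lemma \ref{lem key} we need polynomials of low degree which take the value $1$ at the origin and are small on a given interval.

Recall that the Chebyshev polynomial $T_m$ has degree $m$ and is characterized by
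\[
T_m\Big(\frac{z+z^{-1}}2\Big)=\frac{z^m+z^{-m}}2.
\]
It is bounded by $1$ in absolute value on $[-1,1]$, it is non-decreasing on $[1,\infty)$, and $T_m(1)=1$.
For $\rho>1$ set
\[
\beta(\rho)=\frac{\sqrt\rho+1}{\sqrt\rho-1},\qquad\tau_m(\rho)=T_m\Big(\frac{\rho+1}{\rho-1}\Big).
\]
Taking $z=\beta(\rho)$, and using $\frac{1+x}{1-x}\geq e^{2x}$ for $0\leq x<1$, we see that
\begin{equation}\label{eq tau}
\tau_m(\rho)\geq\tfrac12\beta(\rho)^m\geq\tfrac12e^{2m/\sqrt\rho}.
\end{equation}

\begin{lem}\label{lem chebyshev}
Let $0<a<L$.
\begin{itemize}
\item[(a)]
For any $m\geq0$ there is a polynomial $q$ of degree $m$ such that $q(0)=1$, $|q|\leq1$ on $[0,L]$, and $|q|\leq1/\tau_m(L/a)$ on $[a,L]$.
\item[(b)]
For any $B\geq1$ there is a polynomial $q$ of degree at most $2B\sqrt{L/a}$ such that $q(0)=1$, $|q|\leq1$ on $[0,L]$, and $|q|\leq e^{-B}$ on $[a,L]$.
\end{itemize}
\end{lem}

\begin{proof}
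For (a) take
\[
q(u)=T_m\Big(\frac{L+a-2u}{L-a}\Big)\Big/\tau_m(L/a).
\]
For (b) apply (a) and \eqref{eq tau} with $m=\big\lceil\frac12(B+\log2)\sqrt{L/a}\,\big\rceil$.
Since $B\geq1$ and $L/a>1$, we have $m\leq2B\sqrt{L/a}$.
\end{proof}

\section{The main results}\label{sec main}

By Lemma \ref{lem torus} it is enough to prove the results in the introduction for $G=(\ZZ/p)^r$.

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $n$ and $d$ be as in Definition \ref{def spread}.
If $\tilde b_j\neq0$ then the interval $[j+1,j+c+1]$ is contained in $[n+1,\rho(n+1)]$.
Let $h$ be the polynomial of Lemma \ref{lem chebyshev}(a) with $a=n+1$, $L=\rho(n+1)$ and $m=c-1$.
Since $\sum_j\tilde b_j=b(X)-1$, Lemma \ref{lem key} gives
\begin{equation}\label{eq main}
b(X)\geq1+\frac{\tau_{c-1}(\rho)}c.
\end{equation}
The theorem follows from \eqref{eq tau}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor HC}]
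Write $\beta=\beta(\rho)$.
By Theorem \ref{thm main}, $b(X)\geq2^c$ provided
\begin{equation}\label{eq threshold}
(\beta/2)^c\geq2\beta c.
\end{equation}
If $\rho<9$ then $\beta>2$, so this holds for all $c\gg0$.
If $\rho=4$ then $\beta=3$, and if $\rho=8$ then $\beta=2.09383\dots$.
In these cases \eqref{eq threshold} holds for $c=11$ and for $c=140$ respectively, and $(\beta/2)^c/c$ increases from these values on.

Now suppose that $\rho=2$, so that $\tau_m(\rho)=T_m(3)$.
For $m=0,1,2,3$ these numbers are $1,3,17,99$.
The recurrence $T_{m+1}(3)=6T_m(3)-T_{m-1}(3)$ shows that $T_{m+1}(3)\geq5T_m(3)$ for $m\geq1$.
Hence $T_{c-1}(3)\geq c\,2^c$ for all $c\geq4$, and \eqref{eq main} gives the result in this range.
If $c\leq3$ then \eqref{eq main} gives $b(X)\geq2^c-1$, because $b(X)$ is an integer.
If equality held, the Euler characteristic $\chi(X)$ would be odd and of absolute value less than $2^c$.
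This is impossible, since the length of every orbit of cells is divisible by $p^c$, and therefore so is $\chi(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm spheres}]
We may assume that $c\geq1$.
Set $n=\min_in_i$ and $L=n_1+\dots+n_k+c+1$.
Then
\begin{equation}\label{eq L}
L/n\leq\lambda k+2c.
\end{equation}
The reduced cohomology of $X$ has a basis indexed by the non-empty subsets $S$ of $\{1,\dots,k\}$, in which the element indexed by $S$ has degree $n_S=\sum_{i\in S}n_i$.
The interval $[n_S+1,n_S+c+1]$ is contained in $[\,|S|\,n,L]$.

Let $D$ be the set of those numbers $t=1,2,4,8,\dots$ which do not exceed $k$.
For $t\in D$, the number of subsets $S$ with $t\leq|S|<2t$ is at most
\begin{equation}\label{eq count}
\sum_{i\leq2t}\binom ki\leq\Big(\frac kt\Big)^{2t}\Big(1+\frac tk\Big)^k\leq\Big(\frac kt\Big)^{2t}e^t.
\end{equation}
Let $q_t$ be the polynomial of Lemma \ref{lem chebyshev}(b) with $a=tn$ and $B=2t\log(ek/t)$.
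Let $q_0$ be the one with $a=n$ and $B=\log(ec)$.
Set
\[
h=q_0\cdot\prod_{t\in D}q_t.
\]
Then $h(0)=1$.
All the factors are bounded by $1$ on $[0,L]$, and therefore
\[
|h(u)|\leq\frac1{ec}\Big(\frac{ek}t\Big)^{-2t},\qquad(t\in D,\ tn\leq u\leq L).
\]
By \eqref{eq count}, the right hand side of \eqref{eq key} is at most $e^{-1}\sum_{t\in D}e^{-t}<1$.
So Lemma \ref{lem key} implies that $\deg h\geq c$, and hence
\[
c\leq2\sqrt{L/n}\,\Big(\log(ec)+2\sum_{t\in D}\sqrt t\,\log(ek/t)\Big).
\]
List the elements of $D$ in decreasing order and number them by $\nu=0,1,2,\dots$.
The $\nu$th element $t$ satisfies $2^{-\nu-1}k<t\leq2^{-\nu}k$.
The last sum is therefore at most
\[
\sqrt k\,\sum_{\nu\geq0}2^{-\nu/2}\big(1+(\nu+1)\log2\big)<12\sqrt k.
\]
Together with \eqref{eq L} this gives
\begin{equation}\label{eq c}
c\leq2\sqrt{\lambda k+2c}\,\big(\log(ec)+24\sqrt k\big).
\end{equation}

Suppose first that $2c\geq\lambda k$.
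Then \eqref{eq c} shows that $\sqrt c\leq4\log(ec)+96\sqrt k$, so $c/k$ is bounded by an absolute constant.
Since $\lambda\geq1$, the theorem holds in this case.

Now suppose that $2c<\lambda k$.
Then $\log(ec)\leq\log(e\lambda)+\log k\leq\log(e\lambda)+\sqrt k$, and \eqref{eq c} shows that
\[
c\leq2\sqrt{2\lambda k}\,\big(\log(e\lambda)+25\sqrt k\big)\leq52\sqrt2\,\sqrt\lambda\,\log(e\lambda)\cdot k.
\]

The assertion about finite groups follows by restricting the action to an elementary abelian subgroup of maximal rank.
\end{proof}

Finally, we show that a counterexample to Carlsson's conjecture would give rise to counterexamples of bounded spread and arbitrarily large rank.

\begin{prop}\label{prop joins}
For any prime $p$ the following statements are equivalent.
\begin{itemize}
\item[(a)]
For all $r$, every non-empty finite free $(\ZZ/p)^r$-CW complex $X$ satisfies $b(X)\geq2^r$.
\item[(b)]
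For every $\rho>1$ there is $r_0$ such that this inequality holds whenever $r\geq r_0$ and $X$ has spread at most $\rho$.
\end{itemize}
\end{prop}

\begin{proof}
It is clear that (a) implies (b).
Suppose that (a) fails for a free $G$-complex $X$, where $G=(\ZZ/p)^r$.
Write $b=b(X)$, so $1\leq b<2^r$.
Choose an integer $q\geq1$ such that
\begin{equation}\label{eq q}
e(q+1)\,b^{q+1}<2^{rq}.
\end{equation}
Set $X_{-1}=\emptyset$ and $X_s=X^{*(s+1)}$ for $s\geq0$.
These form an increasing sequence of finite free $G$-CW complexes with contractible union $X_\infty$.
For $s\geq1$ the quotient $X_s/X_{s-1}$ is homotopy equivalent to $\Sigma X_{s-1}\wedge X_+$.
Hence, for any $s\geq0$, the homology $H_*(X_s,X_{s-1};\FF_p)$ has dimension $b(b-1)^s\leq b^{s+1}$ and vanishes in degrees less than $s$.

Let $K\geq1$ and set $m=qK$.
Filter $X_\infty^m$ by the finite free $G^m$-CW complexes
\[
Z_j=\bigcup_{s_1+\dots+s_m\leq j}X_{s_1}\times\dots\times X_{s_m},\qquad(s_i\geq0).
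\]
By the K\"unneth formula, $H_*(Z_j,Z_{j-1};\FF_p)$ is the direct sum of the groups $\bigotimes_iH_*(X_{s_i},X_{s_i-1};\FF_p)$ over the tuples with $s_1+\dots+s_m=j$.
Each summand has dimension at most $b^{m+j}$ and vanishes in degrees less than $j$.
There are $\binom{m+K}K\leq(e(q+1))^K$ tuples with sum at most $K$, so by \eqref{eq q}
\[
b(Z_K)\leq\big(e(q+1)\,b^{q+1}\big)^K<2^{rm}.
\]
Since $X_\infty^m$ is contractible, the reduced homology of $Z_K$ vanishes in degrees less than $K$.
Also, $\dim Z_K\leq(q+1)K(\dim X+1)$ and the corank of $Z_K$ is $rm=rqK$.
Therefore $Z_K$ has spread at most $(q+1)(\dim X+r+1)$.
This number is independent of $K$, whereas the rank of $G^m$ tends to infinity with $K$.
Thus (b) fails.
\end{proof}

\end{document}
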